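\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Hac}{H_{\mathsf{ac}}}
\newcommand{\bx}{\mathbf x}
\newcommand{\slope}{\operatorname{sl}}

\begin{document}

\title{Finite spin groups and absolutely continuous spectrum\\ in systems of low complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

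\begin{abstract}
We prove that every ergodic subshift of linear word complexity is a finite extension of a system with purely singular spectrum. The same holds in every dimension for linearly repetitive Delone sets and for primitive self-affine tilings of finite local complexity. In these classes, all absolutely continuous spectrum is therefore carried by non-trivial representations of a finite spin group, as it is for the Rudin--Shapiro sequence. If there is no singular continuous spectrum, the system is a finite extension of a group rotation. The spin group is recovered from self-joinings, by way of Trofimov's theorem on graphs of polynomial growth and a renormalization argument.
\end{abstract}

\keywords{dynamical spectrum, group extensions, linear complexity, substitution tilings, joinings}
\subjclass[2020]{37A30, 37B10, 37B52, 52C23}
\maketitle

\section{Introduction}

This work concerns the origin of absolutely continuous spectrum in aperiodic order. The classical examples share one design: a finite group of `spins' is attached to a base system, and the spins are arranged so that correlations cancel. This is the case for the Rudin--Shapiro sequence and its relatives \cite{Que,Fra,CGS}, and for the transformation of Mathew and Nadkarni \cite{MN}. Frank and Ma\~nibo \cite{FM} turned the design into a general construction. Their \emph{spin substitutions} are finite abelian extensions of odometers, and a character $\chi$ gives Lebesgue spectrum when the spin matrix satisfies a condition called $\chi$-unitarity. They ask whether any other mechanism exists \cite[Sec.~6]{FM}.

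We consider the structural form of this question, for systems which are given with neither a group nor an odometer. Must absolutely continuous spectrum come from spins at all? Theorem~\ref{thm:main} says that it must.

\begin{quote}
Each of the following is a finite extension of a system with purely singular spectrum:
\begin{itemize}
\item a subshift of linear word complexity, with any ergodic measure;
\item the hull of a linearly repetitive Delone set in $\R^m$;
\item a primitive self-affine tiling system in $\R^m$.
\end{itemize}
\end{quote}

Finite local complexity with respect to translations is assumed throughout. The first class contains all primitive substitutions and all linearly recurrent subshifts. There is no constant-length, Pisot or irreducibility hypothesis, and in the first two classes there is no self-similarity.

For substitutions of constant length the conclusion is classical, since they are finite extensions of odometers \cite{Que}. In general the base can be weakly mixing, and no candidate for it is visible in advance. Earlier results on absolutely continuous components are mainly criteria that exclude them, in terms of the substitution matrix \cite{BeS} or of Lyapunov exponents \cite{BGM,BuS}. Closest to our method is the work of King \cite{King}, King and Thouvenot \cite{KT} and Ryzhikov \cite{Ryz}, who control the joinings of finite rank systems under a mixing or partial mixing hypothesis. Here a single vector with absolutely continuous spectral measure replaces that hypothesis. We also use two familiar ideas. Low complexity forces partial rigidity \cite{DK,Sol,Cre}, and weak limits of the Koopman operators restrict the absolutely continuous spectrum; see \cite{KL}.

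Section~\ref{sec:systems} introduces the systems and their common property, which is that long pieces of orbit are copies of boundedly many \emph{templates}. The results are stated in Section~\ref{sec:results}. We then show that the templates of an absolutely continuous vector satisfy a root-$N$ inequality like that of Rudin and Shapiro. As a consequence, the self-joinings which detect such a vector are finite-to-one and generate graphs of polynomial growth. Trofimov's theorem turns these graphs into finite factors. This settles the self-affine case, and in general it removes the absolutely continuous spectrum near the origin.

Section~\ref{sec:renorm} removes the rest. We rescale a hypothetical counterexample whose complexity is nearly minimal. The limit is again a counterexample, it has no proper finite factor, and its absolutely continuous spectrum reaches the origin. This contradicts Section~\ref{sec:spin}. Examples are given in Section~\ref{sec:examples}.

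\section{Systems of low complexity}\label{sec:systems}

\subsection{Systems and finite factors}
Our results concern probability preserving actions. The rescaling in Section~\ref{sec:renorm} produces skew products of infinite measure, so we allow these from the start.

Let $\R^m$ act continuously on a compact metric space $X_0$, preserving a probability measure $\mu_0$. Let $c$ be a continuous cocycle with values in $\R^k$, where $k\geqslant0$. Then $V=\R^m\times\R^k$ acts on $X=X_0\times\R^k$ by
\[
T_{(t,r)}(x_0,r_0)=(T_tx_0,\ r_0+r+c(t,x_0)),
\]
preserving $\mu=\mu_0\times\mathrm{Leb}$. We call $X$ a {\bf\em system}. It is ergodic if $\mu_0$ is. Translations in $\R^k$ are {\bf\em vertical}, and $\pi\colon V\to\R^m$ is the projection. Probabilities and expectations always concern vertically invariant events and functions, and are computed with $\mu_0$. On a first reading of Section~\ref{sec:spin} one may take $k=0$.

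Put $U_af=f\circ T_a$ and $c_f(a)=\langle U_af,f\rangle$. The spectral measure $\sigma_f$ is given by $c_f(a)=\int e^{2\pi i\langle\xi,a\rangle}\dd\sigma_f(\xi)$. Let $\Hac$ be the space of $f\in L^2(X)$ with absolutely continuous $\sigma_f$. A function $g\colon X\to\C^M$ is {\bf\em flat} if, for every unit vector $e$, the spectral measure of $\langle g,e\rangle$ has compact support and density at most $1$. Multiples of flat scalar functions are dense in $\Hac$. An ergodic system with $\Hac\ne0$ is essentially free, because its stabilizer is almost everywhere constant and annihilates the spectrum.

A {\bf\em joining} is a $V$-invariant measure on $X^N$ with all marginals equal to $\mu$. Modulo simultaneous vertical translations it is an $\R^m$-invariant probability measure, and we treat it as such. For a joining $\lambda$ of two copies, $J_\lambda g(x)=\E_\lambda[g(y)\mid x]$ is a contraction of $L^2(X)$ commuting with $U$. The {\bf\em translates} of $\lambda$ are the laws of $(x,T_uy)$, $u\in V$.

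\begin{definition}
A {\bf\em finite factor of degree $d$} is given by a $V$-invariant Borel equivalence relation $\approx$ on an invariant conull set, whose classes have $d$ points, such that averaging over classes preserves $\mu$. It is {\bf\em singular} if no non-zero element of $\Hac$ is constant on classes. Equivalently, every element of $\Hac$ sums to zero over almost every class.
\end{definition}

In a free system, the points of a class lie in distinct orbits, since $x\approx T_ax$ implies $x\approx T_{ja}x$ for all $j$. In particular, the quotient is free. Actions of discrete groups are treated through suspensions, by means of the following lemma.

\begin{lem}\label{lem:restrict}
Let $V=V_1\times\R^l$, and let the ergodic system $X$ be the suspension of an action of $V_1\times\Z^l$ on $X_1\subset X$. If $\approx$ is a singular finite factor of $X$, then every $F\in L^2(X_1)$ with absolutely continuous spectral measure sums to zero over almost every class of the restriction of $\approx$ to $X_1$.
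\end{lem}

\begin{proof}
The differences of the $\T^l$-coordinates within a class form a finite set. This set is invariant, hence constant. For $\psi\in C_c(\R^l)$ with small support, the function $T_ey\mapsto F(y)\psi(e)$, $y\in X_1$, lies in $\Hac$. If the support is small enough, only points with equal $\T^l$-coordinates contribute to the same class sum.
\end{proof}

For $F\subset\R^m$ write $\overline F=\pi^{-1}F$ and $\langle\varphi,\psi\rangle_F=|F|^{-1}\int_{\overline F}\varphi\cdot\overline\psi$. The {\bf\em name} of $x$ is the function $f_x(a)=f(T_ax)$ on $V$. A {\bf\em box sequence} consists of sets $F_n=A_n[-1,1]^m$, with $A_n\in\mathrm{GL}_m(\R)$, whose inradii tend to infinity. For an $\R^m$-invariant probability measure, $\phi\in L^1$ and fixed $L$, one has
\begin{equation}\label{eq:ergodic}
\sup_{s\in LF_n}\Big|\frac1{|F_n|}\int_{F_n+s}\phi\circ T_t\dd t-\E[\phi\mid\mathrm{Inv}]\Big|\longrightarrow0\quad\text{in }L^1 .
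\end{equation}
Indeed, this is clear for invariant functions and for coboundaries of bounded functions, and the suprema are uniformly bounded sublinear maps on $L^1$. We write $B_R$ for the closed ball of radius $R$.

\subsection{Pattern systems}
A {\bf\em pattern} is a subset of $V$, labelled by a finite alphabet, which $\pi$ maps injectively onto a Delone set. A {\bf\em pattern system} is a closed translation invariant space $X$ of patterns, with common Delone constants and an invariant measure, which has finite local complexity. By this we mean that for each $R$ there are finitely many patches $(x-p)\cap\overline{[-R,R]^m}$ with $p\in x\in X$. Here $T_ax=x-a$ and $X_0=X/\R^k$. A weighted mean of the vertical coordinates of the points near the origin identifies $X$ with $X_0\times\R^k$. A function in $C_c(X)$ is {\bf\em local} if it depends only on $x\cap\overline{[-R,R]^m}$ for some $R$. Local functions are dense in $L^2(X)$.

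The {\bf\em $F$-window} of $x$ is $x\cap\overline F$, taken modulo vertical translations. The windows showing a given patch are parametrized by its position in $\R^m$, so the set of all $F$-windows has a volume $\mathrm v(F)$. Define the {\bf\em slope}
\[
\slope(X)=\limsup_{R\to\infty}\frac{\mathrm v([-R,R]^m)}{(2R)^m}.
\]
For the suspension of a subshift over $\Z$ with word complexity $p$, this is $\limsup p(n)/n$. When $m=1$, we code patterns by their labels and by the differences of consecutive points. If the slope is finite, this coding has linear complexity.

We call $X$ {\bf\em linearly repetitive} if there is a $C$ such that, for all $x,y\in X$ and $R\geqslant1$, some $T_ty$ with $|t|\leqslant CR$ has the same $[-R,R]^m$-window as $x$. Then the slope is finite and $X_0$ is uniquely ergodic \cite{LP}.

\begin{definition}
A pattern system is {\bf\em lean} if it is linearly repetitive, or if $m=1$ and its slope is finite.
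\end{definition}

For self-affine tilings we use the setting of \cite{Sol}. The substitution is primitive, with expansive linear map $Q$ and finite local complexity. The tiling space is minimal and uniquely ergodic. The substitution map $\omega$ satisfies $\omega T_t=T_{Qt}\,\omega$ and preserves $\mu$. It is a homeomorphism if the tilings are non-periodic \cite{Sol2}.

\subsection{Templates}

\begin{definition}\label{def:templates}
A system has {\bf\em finitely many templates} along a box sequence $(F_n)$ if there are $K\in\N$ and measurable maps $i_n\colon X\to\{1,\dots,K\}$ and $s_n\colon X\to\overline{F_n}$ with the following properties. For vertical $r$, one has $i_n(T_rx)=i_n(x)$ and $s_n(T_rx)=s_n(x)+r$. For each $f\in L^2(X)$ there are functions $w_{n,i}\in L^2(V)$, the templates of $f$, such that
\begin{equation}\label{eq:template}
\big\|f_x-w_{n,i_n(x)}(\,\cdot+s_n(x))\big\|_{6F_n}\longrightarrow0\quad\text{in probability}.
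\end{equation}
\end{definition}

It suffices to check \eqref{eq:template} for a dense set of functions. It also suffices to have $s_n\in\overline{LF_n}$ for a fixed $L$, since one can cover $LF_n$ by translates of $F_n$ and increase $K$.

\begin{lem}\label{lem:examples}
The following systems have finitely many templates.
\begin{itemize}
\item[(a)] A linearly repetitive pattern system, along every box sequence of cubes.
\item[(b)] A self-affine tiling system, along $Q^n[-1,1]^m$.
\item[(c)] An ergodic pattern system with $m=1$ and $\Hac\neq0$ whose coding satisfies $\liminf p(n)/n<\infty$. Here there is one sequence $R_n\to\infty$ such that the property holds along $[-LR_n,LR_n]$ for every $L\in\N$.
\end{itemize}
\end{lem}

\begin{proof}
In (a), fix $z\in X$. Every $x$ agrees on $\overline{7F_n}$ with some $T_sz$, where $s\in\overline{LF_n}$ and $L$ is fixed. So the name of $z$, truncated, is a template for any local function. In (b), the same is true with $\omega^nz$ in place of $z$, by repetitivity and the surjectivity of $\omega$.

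In (c), replace the coding by the support of the measure, which is transitive and not periodic. There are a constant $K$ and integers $R_n\to\infty$ with $p(R_n)\leqslant KR_n$ and $p(R_n+1)-p(R_n)\leqslant K$. The Rauzy graph on words of length $R_n$ then has at most $K$ right special vertices. Passing to a subsequence, we may assume that each of these has least period either $o(R_n)$ or at least $\delta R_n$, for a fixed $\delta>0$.

We claim that a word of the first kind occurs within distance $O(R_n)$ of the origin with probability tending to $0$. Let $a_n\in V$ be the displacement over one period; it is bounded away from $0$. For flat $f\neq0$, the spectral theorem gives
\[
\Big\|\frac1M\sum_{j<M}U_{ja_n}f\Big\|^2=O(1/M)\quad\text{uniformly in }n.
\]
Along an occurrence of the word, apart from $o(R_n)$ places at its ends, this average leaves any local function unchanged. If the claim failed, then approximation by local functions and \eqref{eq:ergodic} would bound the upper limit in $n$ of the left side from below, independently of $M$. This is impossible.

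Occurrences of a word of the second kind are at least $\delta R_n$ letters apart. So, with probability tending to $1$, the relevant part of $x$ is a path of length $O(R_n)$ with boundedly many branchings. Every vertex is reached from one of the at most $2K$ successors of right special vertices by a non-branching path of length at most $KR_n$. Hence our paths are subpaths of boundedly many paths of length $O(R_n)$. Reading a local function along these gives its templates.
\end{proof}

\section{Spin extensions and the dynamical spectrum}\label{sec:spin}

\subsection{Statement of results}\label{sec:results}

\begin{theorem}\label{thm:main}
Each of the following has a singular finite factor.
\begin{itemize}
\item[(a)] A subshift over $\Z$ with $p(n)=O(n)$, equipped with any ergodic measure.
\item[(b)] The hull of a linearly repetitive labelled Delone set in $\R^m$, or a linearly repetitive subshift over $\Z^m$.
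\item[(c)] A primitive self-affine tiling system in $\R^m$ of finite local complexity.
\end{itemize}
\end{theorem}

By Rokhlin's skew product theorem, such a system is isomorphic to
\[
Y\times\{1,\dots,d\},\qquad T_t(y,j)=(T_ty,\ \phi(t,y)j),
\]
where $Y$ has purely singular spectrum and the cocycle $\phi$ takes values in a transitive permutation group $G$. This is the {\bf\em spin group}. The space $\Hac$ lies in $L^2(Y)\otimes(\C^d\ominus\C\mathbf 1)$, which involves only non-trivial representations of $G$. In particular, a system in these classes with no proper finite factor has singular spectrum.

If low complexity is known only along some sequence of scales, we have the following.

\begin{theorem}\label{thm:gap}
Let $X$ be an ergodic system with finitely many templates. Then $X$ has a finite factor whose spectral measures are all singular on a fixed neighbourhood of $0$.
\end{theorem}

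\begin{coro}\label{coro:nosc}
Let $X$ be as in Theorem~\textnormal{\ref{thm:main}}, or let it be an ergodic subshift over $\Z$ with $\liminf p(n)/n<\infty$. If $X$ has no singular continuous spectrum, then it is a finite extension of its Kronecker factor, and $\Hac$ is a finite sum of Lebesgue components.
\end{coro}

Theorem~\ref{thm:gap}, Theorem~\ref{thm:main}(c) and the corollary are proved in Section~\ref{sec:weak}. Parts (a) and (b) are proved in Section~\ref{sec:renorm}.

All these statements are trivial if $\Hac=0$. For the rest of this section, $X$ is ergodic, $\Hac\neq0$, and $X$ has finitely many templates along $(F_n)$. Passing to a subsequence and reassigning events whose probability tends to $0$, we assume that the events $\{i_n=i\}$ have probabilities bounded away from $0$.

\subsection{A root-$N$ inequality and finite joinings}

\begin{lem}\label{lem:root}
There is a constant $C$ such that every flat $g\colon X\to\C^M$ has templates $w=w_{n,i}$, valid on $4F_n$ in \eqref{eq:template}, which for large $n$ satisfy
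\[
|\widehat w|^2\leqslant C|F_n|\quad\text{and}\quad\|w\|_2^2\leqslant C|F_n|\,\|g\|^2 .
\]
Consequently, for every function $\varphi$,
\begin{equation}\label{eq:bessel}
\int_V|\langle\varphi,w(\,\cdot+u)\rangle_{F_n}|^2\dd u\leqslant C\|\varphi\|_{F_n}^2 .
\end{equation}
\end{lem}

\begin{proof}
Choose $\varepsilon_n\to0$ so that the error in \eqref{eq:template} is at most $\varepsilon_n$ with probability tending to $1$. Let $\Omega_{n,i}$ be the part of this event where $i_n=i$, and put
\[
w=\E\big[(\mathbf 1_{\overline{6F_n}}\,g_x)(\,\cdot-s_n(x))\ \big|\ \Omega_{n,i}\big].
\]
By convexity, $w$ is within $O(\varepsilon_n)$ of the old template on $5F_n$. So it is a template on $4F_n$. For a unit vector $e$, the function $\E|\langle(\mathbf 1_{\overline{6F_n}}g_x)^\wedge,e\rangle|^2$ is the convolution, in the first $m$ variables, of the spectral density of $\langle g,e\rangle$ with $|\widehat{\mathbf 1}_{6F_n}|^2$. It is therefore at most $|6F_n|$. Translation does not change the modulus of a Fourier transform, and the probability of $\Omega_{n,i}$ is bounded below. Both bounds now follow from Jensen's inequality, and \eqref{eq:bessel} follows from Plancherel's theorem.
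\end{proof}

Choose a continuous injection $\Phi_0=(1,\psi_1,\psi_2,\dots)\colon X_0\to\ell^2$ with $\sum\|\psi_j\|_\infty^2<\infty$, and a bump function $b$ on $\R^k$. Put $\Phi(x_0,r)=b(r)\Phi_0(x_0)$ and
\[
D(x,y)=\int_{\R^k}|\Phi(T_rx)-\Phi(T_ry)|^2\dd r .
\]
This function is bounded and uniformly continuous, and it vanishes only on the diagonal. For small $\varepsilon$, the set $\{D\leqslant\varepsilon\}$ is compact modulo vertical translations. Note that \eqref{eq:template} applies to $\Phi$.

\begin{lem}\label{lem:separate}
Let $(x,y)$ be distributed according to a joining, and let $R>0$. The probability that $i_n(x)=i_n(y)$ and $|s_n(x)-s_n(y)|\leqslant R$, while $x$ and $y$ lie in different orbits, tends to $0$.
\end{lem}

\begin{proof}
The averages of $D(T_tx,T_{t+u}y)$ over $t\in F_n$ are equicontinuous in $u$. They converge in probability, uniformly on $B_R$, to $\overline D(u)=\E[D(x,T_uy)\mid\mathrm{Inv}]$. If $i_n(x)=i_n(y)$ and $u=s_n(x)-s_n(y)\in B_R$, then by \eqref{eq:template} the average at $u$ is $o(1)$, outside an event of vanishing probability. Up to such an event, we thus have $\min_{B_R}\overline D=0$. This implies almost surely that $x=T_uy$ for some $u$.
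\end{proof}

For an ergodic joining $\lambda$ put $\kappa_\lambda(u)=\int f(x)\cdot\overline{g(T_uy)}\dd\lambda$, where $f$ and $g$ will be clear from the context.

\begin{lem}\label{lem:sum}
Let $(x,y_1,\dots,y_N)$ be distributed according to a joining in which $(x,y_j)$ has an ergodic law $\lambda_j$. Suppose that, with positive probability, the $y_j$ lie in distinct orbits. Then, for $f\in L^2(X,\C^M)$ and flat $g\colon X\to\C^M$,
\[
\sum_j\int_V|\kappa_{\lambda_j}(u)|^2\dd u\leqslant KC\|f\|^2 .
\]
\end{lem}

\begin{proof}
Fix $R$. By \eqref{eq:ergodic} and \eqref{eq:template}, the functions $u\mapsto\langle f_x,w_{n,i_n(y_j)}(\,\cdot+s_n(y_j)+u)\rangle_{F_n}$ converge in probability to $\kappa_{\lambda_j}$ in $L^2(B_R)$. Also $\|f_x\|_{F_n}\to\|f\|$. By Lemma~\ref{lem:separate}, on an event of probability bounded below, the balls $s_n(y_j)+B_R$ belonging to the same template are disjoint. Apply \eqref{eq:bessel} to each of the $K$ templates, and let first $n$ and then $R$ tend to infinity.
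\end{proof}

\begin{definition}
An ergodic joining $\lambda$ of two copies of $X$ is {\bf\em active} if $J_\lambda$ does not vanish on $\Hac$.
\end{definition}

Both $J_\lambda$ and its adjoint preserve $\Hac$, so the flip of an active joining is active.

\begin{prop}\label{prop:finite}
\begin{itemize}
\item[(a)] The spectral multiplicity of $\Hac$ is at most $KC$.
\item[(b)] If $\lambda$ is active, then the conditional law of $y$ given $x$ is uniform on a finite set $N_\lambda(x)$.
\item[(c)] For $g\in\Hac$ and $\delta>0$, there are, up to translation, only finitely many ergodic $\lambda$ with $\|J_\lambda g\|\geqslant\delta$. In particular, the active joinings form countably many translation classes.
\end{itemize}
\end{prop}

\begin{proof}
(a) Let $f_1,\dots,f_M$ have orthogonal cyclic subspaces and the same spectral density $\mathbf 1_E$, where $E$ is bounded and $|E|>0$. Apply Lemma~\ref{lem:sum} to the diagonal joining with $f=g=(f_1,\dots,f_M)$. It gives $M^2|E|\leqslant KCM|E|$.

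(b) Choose a flat $g$ with $f=J_\lambda g\neq0$, so that $\kappa_\lambda\neq0$. Take $y_1,\dots,y_N$ conditionally independent given $x$, each with the conditional law $\lambda_x$. For large $N$, Lemma~\ref{lem:sum} shows that almost surely two of them share an orbit. Hence the measure $\tau(B)=\lambda_x\{T_uy:u\in B\}$ on $V$ is non-zero with positive probability. It is an invariant function of $(x,y)$, so it is constant. Since $(x,T_uy)$ is again $\lambda$-typical for $\tau$-almost every $u$, the finite measure $\tau$ is invariant under translation by $\tau$-almost every $u$. Thus $\tau$ is a point mass at $0$, and $\lambda_x$ consists of atoms of one fixed mass.

(c) We may assume that $g$ is flat, with spectrum in a bounded set $E$. By (a), the part of $\Hac$ over $E$ is a finite orthogonal sum of cyclic subspaces, whose generators $f_l$ have indicator functions as spectral densities. Then
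\[
\|J_\lambda g\|^2=\sum_l\int_V|\langle f_l,J_\lambda U_ug\rangle|^2\dd u .
\]
Suppose that $N_\lambda(x)$ and $N_{\lambda'}(x)$ meet a common orbit with positive probability. The finite set $\{u:T_uy\in N_{\lambda'}(x)\}$ is then constant and non-empty $\lambda$-almost surely, so $\lambda'$ is a translate of $\lambda$ by ergodicity. Therefore Lemma~\ref{lem:sum} applies to the conditionally independent coupling of active joinings from distinct classes. It bounds the sum of $\|J_\lambda g\|^2$ over all classes by $KC\sum_l\|f_l\|^2$.
\end{proof}

The next lemma says that an active joining can align two templates in only boundedly many ways.

\begin{lem}\label{lem:offset}
For each active $\lambda$ there are sets $S_n\subset V$ of bounded cardinality such that, for any choice of $v_n\in F_n$,
\[
\lambda\{s_n(T_{v_n}y)-s_n(x)-v_n\in S_n+B_2\}\longrightarrow1 .
\]
\end{lem}

\begin{proof}
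Take a flat $g$ with $f=J_\lambda g\neq0$. Then $f$ is flat as well. Put $2\delta=\int_{B_1}|\kappa_\lambda|^2>0$. With the templates of Lemma~\ref{lem:root}, let $k_{ij}(u)=\langle w^f_{n,i},w^g_{n,j}(\,\cdot+u)\rangle_{F_n}$. By \eqref{eq:bessel}, $\int|k_{ij}|^2\leqslant C^2\|f\|^2$. So the set of $z$ with $\int_{z+B_1}|k_{ij}|^2\geqslant\delta$ is covered by at most $C^2\|f\|^2/\delta$ balls of radius $2$. Let $S_n$ consist of their centres, for all $i,j$.

Now take $i=i_n(x)$, $j=i_n(T_{v_n}y)$ and $z=s_n(T_{v_n}y)-s_n(x)-v_n$. By \eqref{eq:template}, for $u\in B_1$,
\[
k_{ij}(z+u)=\langle f_x,g_y(\,\cdot+u)\rangle_{F_n-\pi s_n(x)}+o(1)
\]
in probability. By \eqref{eq:ergodic}, the right side tends to $\kappa_\lambda(u)$. Hence $z\in S_n+B_2$ with probability tending to $1$.
\end{proof}

\subsection{Construction of the factor}
We use the following theorem, which rests on Gromov's theorem on groups of polynomial growth.

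\begin{theorem}[Trofimov \cite{Tro}]\label{thm:trofimov}
Let $\Gamma$ be a connected, locally finite, vertex-transitive graph of polynomial growth. There is an $\operatorname{Aut}(\Gamma)$-invariant partition of its vertices into finite blocks such that the automorphism group of the quotient graph is virtually nilpotent and has finite vertex stabilizers.\qed
\end{theorem}

\begin{prop}\label{prop:factor}
Let $\mathcal L$ be a finite set of active joinings. There is a finite factor $\approx$ with at least one of the following properties.
\begin{itemize}
\item[(i)] It is singular.
\item[(ii)] For each $\lambda\in\mathcal L$ there is a $u_\lambda\in V$ such that $y\approx T_{u_\lambda}x$ holds $\lambda$-almost surely.
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $\mathcal L$ is closed under flips and contains the diagonal. By \cite[Prop.~B.5]{Zim}, the maps $N_\lambda$ can be taken equivariant everywhere on an invariant conull Borel set. We shrink this set so that it is closed under these maps, and so that its points are free and generic for $\mu_0$. Then any measurable equivariant rule which chooses $y$ at random in this set, given $x$, defines a joining. Indeed, the law of $y$ in $X_0$ is invariant and is carried by generic points.

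\emph{Step 1: the graph of orbits.} Join two distinct orbits if they contain points $x$ and $y\in N_\lambda(x)$ for some $\lambda\in\mathcal L$. This graph is locally finite. The isomorphism type of the ball of a given radius around the orbit of $x$ is invariant, hence almost everywhere constant. After discarding a null set, every component is therefore isomorphic to one vertex-transitive graph $\Gamma$.

Let $S_n$ be the union of the sets given by Lemma~\ref{lem:offset} for $\lambda\in\mathcal L$, and suppose that $|S_n|\leqslant s$. Fix $r$, and let $P_r(x)$ be the finite set of points reached from $x$ by $r$ applications of the maps $N_\lambda$. Each step of the random walk defined by $\mathcal L$ has a mixture of the $\lambda$'s as its law. The endpoints of two independent walks form a joining. So, with probability tending to $1$, Lemma~\ref{lem:offset} applies to all steps and Lemma~\ref{lem:separate} to all pairs of endpoints. Then $s_n(y)-s_n(x)$ is within $2r$ of a sum of $r$ elements of $S_n$, for every $y\in P_r(x)$. Moreover, this sum and $i_n(y)$ determine the orbit of $y$. Hence a ball of radius $r$ in $\Gamma$ has at most $K(r+1)^s$ vertices.

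If $\Gamma$ is finite, regard it as a single block. Otherwise, take the blocks of Theorem~\ref{thm:trofimov}. As they are invariant under $\operatorname{Aut}(\Gamma)$, they transfer canonically to each component. Whether two orbits share a block depends only on the isomorphism type of the doubly rooted component, so it is a Borel condition.

\emph{Step 2: synchronizing a block.} Each orbit is an affine space over $V$. For an orbit $O$ in the component of $x$, let $\tau(x,O)$ be the barycentre of $P_r(x)\cap O$, where $r$ is minimal such that this set is non-empty. Then $\tau(T_ax,O)=T_a\tau(x,O)$. For $x$ and $y$ whose orbits lie in one block $\mathfrak b$, define
\[
x\approx y\iff\sum_{O\in\mathfrak b}\big(\tau(y,O)-\tau(x,O)\big)=0 .
\]
This is an invariant equivalence relation, and each class contains exactly one point of each orbit of its block. So it is a finite factor. If $\Gamma$ is finite, then for $\lambda\in\mathcal L$ there is almost surely a unique $u$ with $y\approx T_ux$. This $u$ is invariant, hence constant, and (ii) holds.

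\emph{Step 3: the infinite case.} Let $\Gamma$ be infinite, and suppose that $g\in\Hac$ is constant on classes, with $\|g\|=1$. Let $G$ be the image of $\operatorname{Aut}(\Gamma)$ in the automorphism group of the graph of blocks. It is infinite, and the stabilizer $G_o$ of a block $o$ is finite. Put $\delta=1/(2|G_o|)$. The distance between the blocks of $x$ and $y$ is constant for each ergodic joining and is unchanged by translation. By Proposition~\ref{prop:finite}(c) and ergodic decomposition, there is an $r$ such that
\begin{equation}\label{eq:far}
\|J_\lambda g\|\leqslant\delta\quad\text{for every joining $\lambda$ carried by pairs at finite block distance}>r.
\end{equation}

Let $G'$ be the centralizer of those elements of $G_o$ which have finite conjugacy classes in $G$. It has finite index. The set $\Delta=\{\gamma:\operatorname{dist}(o,\gamma o)\leqslant r\}$ is finite. For each of the other elements $\eta\in G_o$, the set $\{\gamma:\gamma^{-1}\eta\gamma\in\Delta\}$ is a finite union of cosets of a subgroup of infinite index. By Neumann's lemma \cite{Neu}, finitely many cosets of subgroups of infinite index cannot cover $G'$. So we can choose $\gamma\in G'$ outside these sets and outside $\Delta$. Each element of $G_o$ either fixes $\gamma o$ or moves it by more than $r$. Thus $G_o\gamma o$ consists of $q\leqslant|G_o|$ blocks, at distance more than $r$ from $o$ and from one another.

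Transport these blocks by an isomorphism which takes $o$ to the block of $x$. The resulting set of blocks does not depend on the isomorphism. The $\approx$-classes in a block $\mathfrak b$ form an affine space over $V$, and we select the barycentre of the classes of the points $\tau(x,O)$, $O\in\mathfrak b$. This attaches $q$ classes equivariantly to $x$. Choosing a uniform point in their union defines a joining $\lambda$. If $q>1$, choosing uniform points in two distinct random classes defines a joining $\lambda'$. Both satisfy \eqref{eq:far}. Expanding the square gives
\[
\delta^2\geqslant\|J_\lambda g\|^2=\frac1q+\Big(1-\frac1q\Big)\langle J_{\lambda'}g,g\rangle\geqslant2\delta-\delta=\delta,
\]
where the second term is absent if $q=1$. This is absurd, so (i) holds.
\end{proof}

\begin{coro}\label{coro:maximal}
Suppose that no finite factor of $X$ is singular, and that $\approx$ is a finite factor of maximal degree. Then, for every ergodic joining $\lambda$, the operator $J_\lambda$ acts as $0$ or as some $U_u$ on the elements of $\Hac$ which are constant on classes.
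\end{coro}

\begin{proof}
Let $\lambda$ be active. The joining defined by $\approx$ has finitely many ergodic components. They are active, since they fix a non-zero element of $\Hac$. Apply Proposition~\ref{prop:factor} to these components together with $\lambda$. We are in case (ii). The new class of $x$ meets every orbit that meets its old class or $N_\lambda(x)$. By maximality, $N_\lambda(x)$ lies in the orbits of the old class. So $y\approx T_ux$, with $u$ constant by ergodicity.
\end{proof}

\subsection{Weak limits}\label{sec:weak}
Let $\Delta_a$ be the law of $(x,T_ax)$. A vague limit $\Theta$ of $\Delta_{a_n}$ with $a_n\to\infty$ is a multiple of a joining, because its marginals are invariant and bounded by $\mu_0$. The operator $J_\Theta$ is the weak limit of $U_{a_n}$. It vanishes on $\Hac$ by the Riemann--Lebesgue lemma.

\begin{lem}\label{lem:rigid}
Some such limit $\Theta$ gives positive mass to pairs lying in one orbit.
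\end{lem}

\begin{proof}
Put $v_n=A_ne_1$, $x_l=T_{lv_n}x$ and $s^l=s_n(x_l)$ for $0\leqslant l\leqslant4K$. Cut $F_n$ into four equal slices in the direction $v_n$. There are $l<l'$ for which $i_n(x_l)=i_n(x_{l'})$, and $\pi s^l$ and $\pi s^{l'}$ lie in the same slice. Put
\[
t=(l'-l)v_n-(s^{l'}-s^l).
\]
Then $\pi t\notin\frac14F_n$. Lemma~\ref{lem:offset}, applied to the diagonal and to consecutive points $x_l$, shows that $t$ is within $8K$ of one of boundedly many deterministic vectors, with probability tending to $1$. By \eqref{eq:template} for $\Phi$, the average of $D(z,T_tz)$ over $z=T_\tau x_l$, $\tau\in F_n-\pi s^l\subset2F_n$, tends to $0$ in probability.

On an event of probability at least some $\alpha>0$, the index $l$ and the deterministic vector $a_n$ are fixed. Then $a_n\to\infty$ and, by invariance, for every $\varepsilon>0$,
\[
\liminf_n\ \mu_0\Big\{\min_{|u|\leqslant8K}D(z,T_{a_n+u}z)\leqslant\varepsilon\Big\}\geqslant2^{-m}\alpha .
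\]
The corresponding sets of pairs are compact for small $\varepsilon$. So any vague limit has mass at least $2^{-m}\alpha$ on $\{(z,T_uz):|u|\leqslant8K\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\textnormal{\ref{thm:gap}}]
Let $\Theta=\int\lambda\dd\mathfrak m(\lambda)$ be the ergodic decomposition of the limit in Lemma~\ref{lem:rigid}. The translates of the diagonal have $\mathfrak m$-mass $\alpha>0$. By Proposition~\ref{prop:finite}(c), there is a finite set $\mathcal L$ of active joinings, containing the diagonal, such that the active classes not represented in $\mathcal L$ have mass at most $\alpha/2$.

Apply Proposition~\ref{prop:factor}. In case (i) we are done. In case (ii), every translate of a member of $\mathcal L$ acts as a translation on functions which are constant on classes. For such a function $g\in\Hac$, the equation $J_\Theta g=0$ gives
\begin{equation}\label{eq:limit}
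\Big\|\int_VU_ug\dd\tau(u)\Big\|\leqslant\frac\alpha2\|g\|,
\end{equation}
where $\tau$ is a positive measure of mass at least $\alpha$ which does not depend on $g$. The inequality also holds for the spectral projections of $g$. Hence $\sigma_g$ vanishes on the open set $\{|\widehat\tau|>\alpha/2\}$, which contains $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\textnormal{\ref{thm:main}(c)}]
As $\Hac\neq0$, the tilings are non-periodic and $\omega$ is invertible. Let $v\neq0$ be the translation between two tiles of the same type in a tiling. On a set of positive measure $\alpha$, the tilings $y$ and $T_vy$ agree on some fixed ball $B_\varepsilon$. Then $\omega^ny$ and $T_{Q^nv}\omega^ny$ agree on $Q^nB_\varepsilon$. Let $\Theta$ be a limit of the averages $\frac1N\sum_{n<N}\Delta_{Q^nv}$. It has mass at least $\alpha$ on the diagonal, $J_\Theta$ vanishes on $\Hac$, and $\Theta$ is invariant under $\omega\times\omega$. So its ergodic decomposition $\mathfrak m$ is invariant too.

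Composition with $\omega$ preserves $\Hac$, so $\omega\times\omega$ permutes the countably many active classes. A class of positive mass has a finite period $p$. Its members are parametrized bijectively by $u\in\R^m$, and $\omega^p\times\omega^p$ acts on them by a map $u\mapsto Q^pu+b$. A finite measure invariant under this map is concentrated at its fixed point. Hence the active part of $\mathfrak m$ consists of countably many periodic atoms.

Choose a finite set $\mathcal L$ of these atoms, containing the diagonal, which omits active mass at most $\alpha/2$. Take $p$ such that $\omega^p\times\omega^p$ fixes them all, and apply Proposition~\ref{prop:factor}. If the graph $\Gamma$ is infinite, we are done. If it is finite, the relation $\approx$ is invariant under $\omega^p$, because $\omega^p$ commutes with the maps $N_\lambda$ and is affine on orbits. Thus $Q^pu_\lambda=u_\lambda$, and $u_\lambda=0$. In \eqref{eq:limit}, $\tau$ is then a point mass at $0$ of mass at least $\alpha$. This forces $g=0$.
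\end{proof}

\begin{proof}[Proof of Corollary~\textnormal{\ref{coro:nosc}}]
Pass to the suspension if necessary. By Lemma~\ref{lem:examples}, Theorem~\ref{thm:gap} provides a finite factor $Y$ whose spectrum is pure point near $0$. Since $Y$ is free, the Rokhlin lemma \cite{Lind} gives approximate eigenfunctions at every frequency. So the maximal spectral type of $Y$ has full support. The eigenvalues of $Y$ are therefore dense near $0$, and hence form a dense group.

Multiplication by eigenfunctions shows that the absolutely continuous multiplicity functions of $X$ and of $Y$ are invariant under this group. Thus both are constant almost everywhere. The first is finite by Proposition~\ref{prop:finite}(a), and the second is zero. So $Y$ has pure point spectrum and is a factor of the Kronecker factor of $X$.
\end{proof}

\section{Renormalization}\label{sec:renorm}

Here we prove the following statement. By Lemma~\ref{lem:restrict}, it implies Theorem~\ref{thm:main}(a) and (b).

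\begin{theorem}\label{thm:lean}
Every ergodic lean pattern system has a singular finite factor.
\end{theorem}

\subsection{A lower bound for the slope}

\begin{lem}\label{lem:slope}
An ergodic pattern system with $\Hac\neq0$ has slope at least $1$.
\end{lem}

\begin{proof}
Take a flat $f\neq0$ whose spectral density is an indicator function, so that $\int|c_f|^2=\|f\|^2$. Fix $R$, $\varepsilon>0$ and a local $f'$ with $\|f-f'\|<\varepsilon$. Let $F$ be a large cube and $F'=F+[-R,R]^m$. For independent $x$ and $y$, flatness gives
\begin{equation}\label{eq:collision}
\E\int_{\overline{F'}}|\langle f_x,f_y(\,\cdot+a)\rangle_F|^2\dd a\leqslant\frac{|F'|}{|F|}\|f\|^2 .
\end{equation}
Call $x$ good if $\|f_x-f'_x\|_F<2\varepsilon$, if $\langle f_x(\,\cdot+u),f_x\rangle_F$ is within $\varepsilon$ of $c_f(u)$ on $B_R$, and if $x$ has no non-zero period in $B_{2R}$ over $\frac12F$. By \eqref{eq:ergodic}, freeness and finite local complexity, this has probability $1-o(1)$ as $F$ grows.

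For good $x$, call $a\in\overline F$ a match if $T_ay$ is good and agrees with $x$ on $\overline F$. The balls of radius $R$ around the matches are disjoint. Each contributes at least $\int_{B_R}|c_f|^2-O_R(\varepsilon)$ to the integral in \eqref{eq:collision}. Let $\varrho$ be the density, with respect to volume, of the law of the $F$-window restricted to good points. By the Cauchy--Schwarz inequality, the expected number of matches is
\[
|F|\int\varrho^2\geqslant(1-o(1))\frac{|F|}{\mathrm v(F)} .
\]
Insert this in \eqref{eq:collision}. Then let $F$ grow, let $\varepsilon\to0$, and finally let $R\to\infty$.
\end{proof}

\subsection{The rescaled system}
Until Section~\ref{sec:end}, $X$ is an ergodic lean pattern system, $\approx$ is a finite factor of degree $d$, and $f\neq0$ is a flat scalar function which is constant on classes. By Lemma~\ref{lem:examples} there are cubes $C_n=[-R_n,R_n]^m$ such that $X$ has finitely many templates along $(LC_n)$ for every $L\in\N$. After passing to a diagonal subsequence, we use the templates of Lemma~\ref{lem:root} at all these scales.

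Fix a non-principal ultrafilter, along which all limits in $n$ are now taken. Let $\A$ be the group of sequences $a=(a_n)$ in $V$ with $\pi a_n=O(R_n)$, modulo those with $\lim a_n=0$. It contains $V$ as the constant sequences, and $\A/V$ is torsion-free. Define $h\colon\A\to\R^m$ by $h(a)=\lim\pi a_n/R_n$.

For sequences $\varphi,\varphi'$ of functions on $V$ and a bounded set $B\subset\R^m$, put
\[
(\varphi,\varphi')_B=\lim R_n^{-m}\int_{\overline{R_nB}}\varphi_n\overline{\varphi'_n}.
\]
We identify two sequences on $B$ if their difference has norm zero there. A function $\chi$ on $\R^m$ acts on sequences as multiplication by $\chi(\pi(\cdot)/R_n)$. We omit $B$ if one of the sequences is supported over a bounded set.

For a sequence $\bx=(x_n)$ in $X$, let $\varphi_\bx=(f_{x_n})$. We use the ultraproduct (Loeb) probability measure on such sequences \cite{Loeb}. A quantity that tends to $0$ in probability has limit $0$ almost surely. Hence almost every $\bx$, together with the $d$ sequences equivalent to it, has the following properties.
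\begin{itemize}
\item[\textbf{(T1)}] The convergence \eqref{eq:ergodic} holds, on all boxes of size comparable to $R_n$, for a countable family of functions. The family contains a dense subset of $C(X_0)$ and the other functions which are averaged below.
\item[\textbf{(T2)}] The template approximations of $f$ hold at $T_{R_nt}x_n$, for all scales $L$ and all $t\in\mathbb Q^m$.
\end{itemize}
We call these sequences, and their translates by $\A$, {\bf\em typical}. Since $f$ has derivatives in $L^2$, the translates $\varphi_\bx(\,\cdot+a)$, $a\in\A$, are well defined for typical $\bx$, and the functions of $u\in V$ considered below are equicontinuous. By \textbf{(T1)},
\begin{equation}\label{eq:white}
(\varphi_\bx(\,\cdot+u),\varphi_\bx)_B=|B|\,c_f(u)\qquad\text{for all boxes $B$ and all }u\in V .
\end{equation}
Approximating $f$ by local functions, we also see that, for typical sequences,
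\begin{equation}\label{eq:local}
x_n=x_n'\text{ on }\overline{R_nB}\quad\Longrightarrow\quad\varphi_\bx=\varphi_{\bx'}\text{ on }B .
\end{equation}

Let $w_i=(w_{n,i})$ be the templates of $f$ along $(C_n)$. Call $p\in\A$ a {\bf\em marker of type $i$} of $\bx$ if $\varphi_\bx(\,\cdot+p)=w_i$ on $[-1,1]^m$.

\begin{lem}\label{lem:marker}
For each $L$, the markers of a typical $\bx$ over a cube of side $L$ form a finite set, and these sets fall into finitely many translation classes. The cubes $h(p)+[-1,1]^m$ cover $\R^m$.
\end{lem}

\begin{proof}
Let $L\geqslant2$. By \textbf{(T2)}, on $[-4L,4L]^m$ the name $\varphi_\bx$ equals $w(\,\cdot+s)$, where $w$ is one of the finitely many templates along $(LC_n)$ and $h(s)\in[-L,L]^m$. The same holds around every rational point. So it suffices to show that $w$ has finitely many markers over $[-2L,2L]^m$.

At a marker $p$ of type $i$, \eqref{eq:white} gives $(w(\,\cdot+p+u),w_i)_{[-1,1]^m}=2^mc_f(u)$ for $u\in V$. Since $|c_f(u)|<c_f(0)$ for $u\ne0$, distinct markers of one type are distinct modulo $V$. Their representatives therefore drift apart, and \eqref{eq:bessel} bounds their number. The last claim is \textbf{(T2)} for $L=1$, since $-s$ is then a marker.
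\end{proof}

Fix a translation invariant total order on the torsion-free abelian group $\A$. Among the markers with a given value of $h$, keep the least one and label it with its least type. We obtain a labelled set $P(\bx)\subset\A$. It is equivariant under $\A$, and it is the same for equivalent sequences.

By Lemma~\ref{lem:marker}, the differences within the sets $P(\bx)$ generate a finitely generated group $\Lambda$. Write
\[
\G=V+\Lambda\cong V\times\Z^l\ \subset\ V'=V\times\R^l ,
\]
and extend $h$ linearly to $V'$. We use $h$ as the projection of $V'$ onto $\R^m$, so that all of $V$ is now vertical. Let $X'$ be the closure of the set of $V'$-translates of the patterns $P(\bx)-p$, where $\bx$ is typical and $p\in P(\bx)$. The law of $P(\bx)$, moved into $V'$ by a translation which preserves $h$, is an invariant probability measure on $X'_0$. This makes $X'$ a pattern system, which need not be ergodic. It is the suspension of the $\G$-action on the set $X''$ of its patterns that lie in $\G$.

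\begin{lem}\label{lem:lean}
The system $X'$ is lean, and $\slope(X')\leqslant\slope(X)/d$.
\end{lem}

\begin{proof}
By \eqref{eq:local}, if two typical sequences agree over $(L+2)C_n$, then their sets $P$ agree over $[-L,L]^m$. So $X'$ is linearly repetitive if $X$ is.

Up to arbitrarily small volume, the set of $[-L,L]^m$-windows of $X'$ is a finite disjoint union of cells. Here each cell is traversed injectively by the windows of $P(\bx)-(R_nt)$, where $\bx$ is typical and $t$ runs through a closed box $B$. For each cell, take the $d$ sequences equivalent to its $\bx$. We claim that, for a set of $n$ in the ultrafilter, the $(L+2)C_n$-windows of the points $T_tx_n$, $t\in R_nB$, are all distinct, as the cell, the sequence and $t$ vary.

Otherwise $T_{a_n}x_n$ and $T_{a'_n}x'_n$ agree over $(L+2)C_n$, for two different such choices and suitable vertical components of $a_n,a_n'$. Then $P(\bx)-a$ and $P(\bx')-a'$ agree over $[-L,L]^m$. So the cells coincide, $P(\bx)=P(\bx')$ and $h(a)=h(a')$. As $h$ is injective on $P(\bx)$, we get $\lim(a_n-a_n')=0$. If $\bx=\bx'$, uniform discreteness gives $a_n=a'_n$, so the choices were not different. If $\bx\neq\bx'$, then distinct equivalent points stay at distance $o(1)$ along a box of size comparable to $R_n$. This contradicts \textbf{(T1)}, applied to the distance from a point to the rest of its class in a bounded vertically invariant metric.

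The claim gives $dR_n^m\sum|B|\leqslant\mathrm v((L+2)C_n)$. Hence the $[-L,L]^m$-windows of $X'$ have volume at most $(2L+4)^m\slope(X)/d$.
\end{proof}

\subsection{The spectrum of the rescaled system}
Over any bounded set, a pattern $y\in X''$ agrees with some $P(\bx)$. It therefore has a name $\varphi_y$, which equals $w_i(\,\cdot-p)$ on the cube around each of its points $p$ of type $i$, and which is locally the name of a typical sequence. Let $\mathcal B$ be the separable Hilbert space spanned by the $\G$-translates of the sequences $\chi w_i$, where $\chi$ is smooth and supported in $[-1,1]^m$. By \eqref{eq:white}, it contains $\mathbf 1_B\varphi_y$ for every $y\in X''$ and every bounded polytope $B$.

\begin{lem}\label{lem:ac}
For each $b\in\mathcal B$, the function $F_b(y)=(\varphi_y,b)$ lies in $L^2(X'')$ and has absolutely continuous spectral measure. The system $X'$ has finitely many ergodic components, and $\Hac\neq0$ for each of them.
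\end{lem}

\begin{proof}
With a suitable normalization, the invariant measure on $X''$ is obtained as follows. Sample $\bx$, take $a$ in the coset $P(\bx)+\G$ according to Haar measure, subject to $h(a)\in(0,1)^m$, and form $P(\bx)-a$. Finitely many bounded pieces of distinct cosets of $V$ have disjoint representatives for a set of $n$ in the ultrafilter. By Fatou's lemma and flatness,
\[
\|F_b\|^2\leqslant\lim\ \E\int_{\overline{[0,R_n]^m}}\Big|R_n^{-m}\int_Vf_x(a+u)\overline{b_n(u)}\dd u\Big|^2\dd a
\leqslant\lim R_n^{-m}\|b_n\|_2^2=\|b\|^2 .
\]
Also $F_b(y-g)=F_{b(\cdot-g)}(y)$. So $b\mapsto F_b$ is an antilinear contraction which intertwines translations.

For $b=\chi w_i$, Lemma~\ref{lem:root} gives $|\widehat b_n|^2=O(R_n^m)$, since $\widehat\chi$ is integrable. Hence $\|\psi*b\|=O(\|\psi\|_2)$ for $\psi\in C_c(\G)$, which means that $b$ has bounded spectral density for the action of $\G$. Thus $\mathcal B$ has absolutely continuous spectrum, and so do the functions $F_b$.

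For each $y$, some $F_b(y)$ is non-zero. So every ergodic component of positive weight has $\Hac\neq0$. In the linearly repetitive case there is only one component. If $m=1$, the coding of $X'$ has linear complexity, and so it has finitely many non-atomic ergodic measures \cite{CK}. Its countably many periodic measures have weight zero, since they give systems that are not free.
\end{proof}

The functions $F_b$ need not have any spectrum near the origin. The next proposition shows that some other function does. Its first step adapts the count of interior against boundary points by which compactly supported eigenfunctions are found in \cite{KLS}.

\begin{prop}\label{prop:origin}
There is no neighbourhood of $0$ on which all spectral measures of $X'$ are singular.
\end{prop}

\begin{proof}
Cut $\varphi_y$ along the Voronoi cells of $h(y)$. This gives $\varphi_y=\sum_{p\in y}b_{j(p)}(\,\cdot-p)$, where $j(p)$ records a patch of fixed radius around $p$, and $b_j\in\mathcal B$. For each of the finitely many pairs $e=(j,j')$, let $\rho_e(v)$ be the frequency of pairs of points $p,p'$ with patches $j,j'$ and $p-p'=v$. Put $\gamma_e(g)=(b_j(\,\cdot+g),b_{j'})$.

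For $g\in\Lambda$, the expectation of $(\varphi_\bx(\,\cdot+g),\varphi_\bx)_{[0,1]^m}$ equals $\lim c_f(g_n)$, because these averages are uniformly integrable. By the Riemann--Lebesgue lemma, the limit is $0$ unless $g\in V$. Expanding the names, we obtain
\begin{equation}\label{eq:convolution}
\sum_e\gamma_e*\rho_e=\beta\quad\text{on }\Lambda,\qquad\text{where }\beta=c_f\,\mathbf 1_{\Lambda\cap V}.
\end{equation}
Write $\Lambda_L=\{v\in\Lambda:|h(v)|_\infty\leqslant L\}$. Each $\rho_e$ has finite support within each $\Lambda_L$. Each $\gamma_e$ is supported in one tube $\Lambda_A$, though its support may be infinite. The function $\beta$ is strictly positive definite, since $\sigma_f$ is absolutely continuous.

\emph{Step 1: for every $L$ there are finitely supported functions $p_e$ and $q\neq0$ on $\Lambda_{2A}$ with $\sum p_e*\rho_e=q$ on $\Lambda_L$.}
Identify $\Lambda$ with $\Z^r$, with its Euclidean norm. We may assume that $A$ was chosen so large that $\Lambda_A\cap B_N$ has at least a constant times $N^{r-m}$ points. Let $M$ bound the norms of the points of $\Lambda_{L+2A}$ at which some $\rho_e$ is non-zero. The shell $\{v\in\Lambda_{2A}:N<|v|\leqslant N+2M\}$ has $O(N^{r-m-1})$ points, and is eventually empty if $r=m$. So, for large $N$, there is a function $\psi\neq0$ on $\Lambda_A\cap B_N$ such that all $\psi*\gamma_e$ vanish on the shell. Put
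\[
p_e=\mathbf 1_{B_N}(\psi*\gamma_e),\qquad q=\mathbf 1_{B_{N+M}}(\psi*\beta).
\]
At points of $\Lambda_L\cap B_{N+M}$ the required equation follows from \eqref{eq:convolution}. At the other points of $\Lambda_L$ both sides vanish. Finally, $\langle q,\psi\rangle=\langle\psi*\beta,\psi\rangle>0$.

\emph{Step 2: choice of a fibre.}
Write $\G=\G_0\times Z$, where $\G_0=\ker h|_\G$ and $Z\cong\Z^{l'}$. Then $h$ is injective on $Z$. For a character $\xi$ of $\G_0$, take the partial Fourier transform at $\xi$. The transforms $\rho_e^\xi$ are the Fourier coefficients of the entries $\Sigma_e^\xi$ of a positive matrix measure $\Sigma^\xi$ on $\T^{l'}$. For $\psi\in C_c(\G_0)$, the functions $y\mapsto\sum_{p\in y,\,j(p)=j}\psi(p)$ have the joint spectral measure $|\widehat\psi(\xi)|^2\,\Sigma^\xi(\mathrm d\theta)\dd\xi$, up to normalization and reflection.

Suppose that the proposition is false. Then, for a set of $\xi$ of positive measure, $\Sigma^\xi$ is singular on a non-empty open set $O\subset\T^{l'}$. The dual of $\G_0$ is connected, so each function $q$ of Step~1 has $q^\xi\neq0$ for almost every $\xi$. Fix a $\xi$ with both properties, the second for all $L\in\N$, and drop it from the notation. The statement of Step~1 now holds on $Z$.

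\emph{Step 3: a square summable solution.}
For $\tau\in\R^m$ let $Z(\tau,L)=\{v\in Z:|h(v)-\tau|_\infty\leqslant L\}$. Let $S_L(\tau)$ be the space of tuples $((p_e),q)$ of functions in $\ell^2(Z(\tau,3A))$ such that $\sum p_e*\rho_e=q$ on $Z(\tau,L)$. It is closed, since only finitely many values of the $\rho_e$ are involved. Let $S^0_L(\tau)$ be its subspace where $q=0$.

These measurable fields of spaces are covariant: adding $h(v)$ to $\tau$ translates them by $v$. On covariant fields of operators, $\operatorname{Tr}B=\int_{\R^m}\operatorname{tr}B_\tau(0,0)\dd\tau$ is a normal trace, as one sees by changing variables in $\operatorname{Tr}B^*B$. Define the dimension of a field of spaces as the trace of its projection. The field $\ell^2(Z(\tau,L))$ has dimension $(2L)^m$. By polar decomposition, the existence of a bounded injective covariant map implies an inequality of dimensions.

Take a solution $((p_e),q)$ from Step~1, with $L+A$ in place of $L$. Convolution with it maps $\ell^2(Z(\tau,A))$ into $S_L(\tau)$. This map is injective modulo $S_L^0(\tau)$, because $\widehat q\neq0$ almost everywhere. Hence
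\[
\dim S_L-\dim S_L^0\geqslant(2A)^m .
\]
Both fields decrease with $L$ and have finite dimension, so the inequality persists for their intersections. For some $\tau$ there are therefore $p_e,q\in\ell^2(Z(\tau,3A))$ with $q\neq0$ and $\sum p_e*\rho_e=q$ on all of $Z$.

\emph{Step 4: contradiction.}
The measure $\operatorname{tr}\Sigma$ has finitely many non-zero Fourier coefficients in $Z(0,6A)$. So $\int|\widehat p|^2\dd\operatorname{tr}\Sigma=O(\|p\|_2^2)$ for finitely supported $p$ on $Z(\tau,3A)$. By approximation, $p_e*\rho_e$ is the sequence of Fourier coefficients of a measure which is absolutely continuous with respect to $\operatorname{tr}\Sigma$. Hence $\widehat q\dd\theta$ is singular on $O$, that is, $\widehat q=0$ almost everywhere on $O$.

Consider the linear action of $\R^m$ on $\T^{l'}$ dual to $h$. Its orbits are dense, since $h$ is injective on $Z$. As $h$ is bounded on the support of $q$, the function $\widehat q$ is band-limited, and hence real analytic, along almost every orbit. Every orbit meets $O$, so $q=0$. This contradicts Step~3.
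\end{proof}

\subsection{Completion of the proof}\label{sec:end}
Call an ergodic lean pattern system {\bf\em bad} if none of its finite factors is singular. If $X$ is bad, the construction above applies to each of its finite factors.

\begin{prop}\label{prop:bad}
Let $X$ be bad, and let $X'$ be constructed from a finite factor of maximal degree. Then every ergodic component of $X'$ is bad.
\end{prop}

\begin{proof}
Suppose that a component has a singular finite factor. By Lemmas~\ref{lem:restrict} and \ref{lem:ac}, and the separability of $\mathcal B$, there are $y_1,\dots,y_N\in X''$, with $N\geqslant1$, such that $\sum_jF_b(y_j)=0$ for all $b\in\mathcal B$. Taking $b=\mathbf 1_{[0,1]^m}\sum_j\varphi_{y_j}$, we find typical sequences $\bx^1,\dots,\bx^N$ with
\begin{equation}\label{eq:relation}
\varphi_{\bx^1}+\dots+\varphi_{\bx^N}=0\quad\text{on }[0,1]^m .
\end{equation}

Consider the distribution of $(T_tx^1_n,\dots,T_tx^N_n)$, with $t$ uniform in $[0,R_n]^m$, modulo vertical translations. Measure vertical coordinates relative to the first point, and pass to the limit in the compact space $X_0^N\times(\R^k\cup\{\infty\})^{N-1}$. The limit is invariant. By \textbf{(T1)}, its marginals on $X_0$ equal $\mu_0$.

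Let $I\ni1$ be the random set of indices with finite relative vertical coordinate. We claim that $\sum_{j\in I}f(T_rx^j)=0$ almost surely, for almost every vertical $r$. To see this, normalize $x^1$ to have vertical coordinate $0$. For local $f'$ and $\chi\in C_c(\R^k,[0,1])$, the function
\[
\int_{\R^k}\chi(r)\Big|\sum_{j\in I}f'(T_rx^j)\Big|^2\dd r
\]
is continuous on the compact space. By \eqref{eq:relation} and \textbf{(T1)}, its mean is at most $N^2\|f-f'\|^2$. The claim follows on letting $f'\to f$.

On a typical ergodic component the set $I$ is constant, and the law of $(x^1,x^j)$ for $j\in I$ is an ergodic joining $\lambda_j$. Conditioning on $x^1$ gives $\sum_{j\in I}J_{\lambda_j}f=0$, where $J_{\lambda_1}$ is the identity. By Corollary~\ref{coro:maximal}, a non-empty finite sum of translates $U_{u_j}f$ vanishes. But the exponential polynomial $\sum e^{2\pi i\langle\xi,u_j\rangle}$ is non-zero at $0$, so its zero set is Lebesgue null. This contradicts $0\ne f\in\Hac$.
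\end{proof}

\begin{proof}[Proof of Theorem~\textnormal{\ref{thm:lean}}]
Fix $m$, allow any $k$, and suppose that bad systems exist. Let $\sigma$ be the infimum of their slopes. By Lemma~\ref{lem:slope}, $\sigma\geqslant1$.

Let $X$ be any bad system with $\slope(X)<2\sigma$. By Lemmas~\ref{lem:slope}, \ref{lem:lean} and \ref{lem:ac}, its finite factors have degree at most $\slope(X)$. Choose one of maximal degree $d$ and construct $X'$. The components of $X'$ are bad by Proposition~\ref{prop:bad}, so
\[
\sigma\leqslant\slope(X')\leqslant\slope(X)/d<2\sigma/d .
\]
Hence $d=1$. We have shown that a bad system of slope less than $2\sigma$ has no proper finite factor.

This applies to the finitely many components of $X'$. They have finitely many templates by Lemma~\ref{lem:examples}. By Theorem~\ref{thm:gap}, each of them has only singular spectrum on some neighbourhood of $0$. So the same is true of $X'$, contrary to Proposition~\ref{prop:origin}.
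\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}[Spin substitutions]
An aperiodic primitive spin substitution with group $G$ is a $G$-extension of its digit odometer \cite{FM}. One may take the odometer as the singular factor. The vanishing of the class sums then says that $\Hac$ lies in the sum of the spaces $H^\chi$ with $\chi$ non-trivial.
\end{example}

\begin{example}[A weakly mixing base]
Let $\zeta=e^{2\pi i/3}$. Over the alphabet $\{0,1,\zeta,\zeta^2\}$, define words by $A_{0,j}=1$ and
\[
A_{n+1,j}=A_{n,0}\,(\zeta^jA_{n,1})\,0\,(\zeta^{2j}A_{n,2}),\qquad j=0,1,2 .
\]
This places the spin matrix of the triomino substitution of \cite{FM} over Chacon's construction. Every word of length at most $|A_{n,0}|$ in the resulting subshift lies in two consecutive blocks of level $n$, possibly separated by $0$. Hence the complexity is linear.

The matrix $(\zeta^{ij}/\sqrt3)$ is unitary, so the polynomials with coefficient words $A_{n,j}$ satisfy $\sum_j|A_{n,j}(z)|^2=3^{n+1}$ for $|z|=1$. A word of length $N$ splits into boundedly many blocks of each level and some zeros, so its polynomial is $O(\sqrt N)$ on the circle. Thus $x\mapsto x_0$ is a non-zero element of $\Hac$ for every ergodic measure. Taking absolute values maps the subshift onto Chacon's subshift, which is weakly mixing. The system is therefore not a finite extension of a rotation, and `singular' in Theorem~\ref{thm:main} cannot be replaced by `pure point'.
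\end{example}

\begin{example}[Finite multiplicity is not enough]
The recent preprint \cite{OAI} constructs a transformation with simple Lebesgue spectrum on the functions of mean zero. Every finite factor of such a transformation still has absolutely continuous spectrum. So Theorem~\ref{thm:main} does not follow from the finiteness of spectral multiplicity. We make no use of \cite{OAI} in the proofs.
\end{example}

\section{Summary and outlook}

For a system in any of the three classes of Theorem~\ref{thm:main}, the picture is as follows.
\begin{enumerate}
\item There is a finite factor with singular spectrum, and $\Hac$ lies in the part of $L^2$ on which the spin group acts without fixed vectors (Theorem~\ref{thm:main}).
\item Every ergodic self-joining which detects $\Hac$ is finite-to-one. If $\Hac\neq0$, the measurable centralizer is finite modulo translations (Proposition~\ref{prop:finite}).
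\item Without singular continuous spectrum, the base is a group rotation (Corollary~\ref{coro:nosc}).
\end{enumerate}
We have not treated the finer questions of \cite[Sec.~6]{FM}, which ask which spin matrices give Lebesgue spectrum, and with what multiplicity. Our arguments suggest two further problems.

\begin{question}
Does every ergodic subshift with $\liminf p(n)/n<\infty$ have a singular finite factor? Theorem~\ref{thm:gap} applies to the suspension, but Section~\ref{sec:renorm} needs a complexity bound at all scales.
\end{question}

\begin{question}
Can the base $Y$ in Theorem~\ref{thm:main} be chosen so that $\Hac$ is invariant under multiplication by $L^\infty(Y)$? This would extend the spectral purity of the spaces $H^\chi$ to bases without eigenfunctions.
\end{question}

\begin{thebibliography}{BGM19}

\bibitem[BGM19]{BGM}
Baake M, G\"ahler F and Ma\~nibo N, Renormalisation of pair correlation measures for primitive inflation rules and absence of absolutely continuous diffraction, \textit{Commun. Math. Phys.} \textbf{370} (2019) 591--635.

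\bibitem[BeS19]{BeS}
Berlinkov A and Solomyak B, Singular substitutions of constant length, \textit{Ergodic Th. \& Dynam. Syst.} \textbf{39} (2019) 2384--2402.

\bibitem[BuS20]{BuS}
Bufetov A and Solomyak B, A spectral cocycle for substitution systems and translation flows, \textit{J. Anal. Math.} \textbf{141} (2020) 165--205.

\bibitem[CGS18]{CGS}
Chan L, Grimm U and Short I, Substitution-based structures with absolutely continuous spectrum, \textit{Indag. Math.} \textbf{29} (2018) 1072--1086.

\bibitem[Cre22]{Cre}
Creutz D, Measure-theoretically mixing subshifts of minimal word complexity, \texttt{arXiv:2206.10047}.

\bibitem[CK19]{CK}
Cyr V and Kra B, Counting generic measures for a subshift of linear growth, \textit{J. Eur. Math. Soc.} \textbf{21} (2019) 355--380.

\bibitem[DK78]{DK}
Dekking F M and Keane M, Mixing properties of substitutions, \textit{Z. Wahrsch. Verw. Gebiete} \textbf{42} (1978) 23--33.

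\bibitem[Fra03]{Fra}
Frank N P, Substitution sequences in $\Z^d$ with a nonsimple Lebesgue component in the spectrum, \textit{Ergodic Th. \& Dynam. Syst.} \textbf{23} (2003) 519--532.

\bibitem[FM21]{FM}
Frank N P and Ma\~nibo N, Spectral theory of spin substitutions, \texttt{arXiv:2108.08642}.

\bibitem[KL20]{KL}
Kanigowski A and Lema\'nczyk M, Spectral theory of dynamical systems, in \textit{Encyclopedia of Complexity and Systems Science}, Springer (2020).

\bibitem[Kin88]{King}
King J L, Joining-rank and the structure of finite rank mixing transformations, \textit{J. Anal. Math.} \textbf{51} (1988) 182--227.

\bibitem[KT91]{KT}
King J L and Thouvenot J-P, A canonical structure theorem for finite joining-rank maps, \textit{J. Anal. Math.} \textbf{56} (1991) 211--230.

\bibitem[KLS03]{KLS}
Klassert S, Lenz D and Stollmann P, Discontinuities of the integrated density of states for random operators on Delone sets, \textit{Commun. Math. Phys.} \textbf{241} (2003) 235--243.

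\bibitem[LP03]{LP}
Lagarias J C and Pleasants P A B, Repetitive Delone sets and quasicrystals, \textit{Ergodic Th. \& Dynam. Syst.} \textbf{23} (2003) 831--867.

\bibitem[Lin75]{Lind}
Lind D A, Locally compact measure preserving flows, \textit{Adv. Math.} \textbf{15} (1975) 175--193.

\bibitem[Loe75]{Loeb}
Loeb P A, Conversion from nonstandard to standard measure spaces and applications in probability theory, \textit{Trans. Amer. Math. Soc.} \textbf{211} (1975) 113--122.

\bibitem[MN84]{MN}
Mathew J and Nadkarni M G, A measure preserving transformation whose spectrum has Lebesgue component of multiplicity two, \textit{Bull. London Math. Soc.} \textbf{16} (1984) 402--406.

\bibitem[Neu54]{Neu}
Neumann B H, Groups covered by permutable subsets, \textit{J. London Math. Soc.} \textbf{29} (1954) 236--248.

\bibitem[OAI26]{OAI}
OpenAI, A smooth three-torus diffeomorphism with simple Lebesgue spectrum, preprint (2026), \texttt{github.com/openai/math}.

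\bibitem[Que10]{Que}
Queff\'elec M, \textit{Substitution Dynamical Systems---Spectral Analysis}, 2nd ed., LNM 1294, Springer, Berlin (2010).

\bibitem[Ryz93]{Ryz}
Ryzhikov V V, Mixing, rank, and minimal self-joining of actions with an invariant measure, \textit{Russian Acad. Sci. Sb. Math.} \textbf{75} (1993) 405--427.

\bibitem[Sol97]{Sol}
Solomyak B, Dynamics of self-similar tilings, \textit{Ergodic Th. \& Dynam. Syst.} \textbf{17} (1997) 695--738; erratum \textbf{19} (1999) 1685.

\bibitem[Sol98]{Sol2}
Solomyak B, Nonperiodicity implies unique composition for self-similar translationally finite tilings, \textit{Discrete Comput. Geom.} \textbf{20} (1998) 265--279.

\bibitem[Tro85]{Tro}
Trofimov V I, Graphs with polynomial growth, \textit{Math. USSR-Sb.} \textbf{51} (1985) 405--417.

\bibitem[Zim84]{Zim}
Zimmer R J, \textit{Ergodic Theory and Semisimple Groups}, Birkh\"auser, Boston (1984).

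\end{thebibliography}

\end{document}
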